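\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{conv}[prop]{Convention}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\title{Moments of $L$-functions of cusp forms on $\mathrm{PGL}_2$ over $\F_q(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

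\begin{document}

\begin{abstract}
We study harmonic averages of $L(\frac12,\pi)^k$ and their shifts, where $\pi$ runs over the cusp forms on $\mathrm{PGL}_2$ over $\F_q(T)$ whose level is a large odd power of the infinite place. For every $k$, and every fixed $q$ that is large in terms of $k$ and has characteristic greater than $2k+2$, we prove the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for this family, with a power saving. The proof writes the moment as an exponential sum over polynomial matrices and studies its vanishing cycles. A quadratic algebra controls their top cohomology groups, and we identify it by letting $q\to\infty$ and using the functional equation.

As an application we obtain the Keating--Snaith asymptotic for all integer moments of the central value.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about modular forms is to evaluate the harmonic average of $L(\frac12,f)^k$ over the newforms of growing level. Keating and Snaith \cite{KS} predicted the leading term from random orthogonal matrices, and Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted the complete main term. Over $\mathbb Q$, and with no further averaging, asymptotics are known for $k\le4$. The fourth moment is due to Kowalski, Michel and VanderKam \cite{KMV} for prime level and to Balkanova \cite{Bal} for prime power level. For $k=5$ there are upper bounds \cite{KY}.

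Over $\F_q(T)$ with $q$ large and fixed, all moments of quadratic Dirichlet $L$-functions are known, by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. These results, and related ones such as \cite{Ma}, use the homology of braid groups, which act because the family is parametrized by a configuration space. Sawin \cite{Saw20} reduced the conjecture for short interval characters to a vanishing hypothesis. He noted that his method is not available for automorphic forms on groups of higher rank, for lack of an equidistribution theory even as $q\to\infty$. We know of no earlier asymptotic with $k\ge5$ for the family of all cusp forms on $\mathrm{PGL}_2$ of a given level over a global field.

We now describe our family. Let $K=\F_q(T)$ have characteristic $p$, and let $N\ge1$ be odd. Let $\mathcal F_N$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_2$ over $K$ that are unramified at the finite places and have conductor exponent $N+4$ at $\infty$. The substitution $T\mapsto1/T$ turns these into the newforms of level $T^{N+4}$. If $\lambda_\pi(F)$ are the unitarily normalized Hecke eigenvalues, then
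$$L(z,\pi)=\sum_{F\text{ monic}}\lambda_\pi(F)(z/\sqrt q)^{\deg F}$$
is a polynomial of degree $N$, and $L(z,\pi)=\varepsilon_\pi z^NL(1/z,\pi)$ with $\varepsilon_\pi=\pm1$. The central point is $z=1$. We write $\mathbb E$ for the average over $\mathcal F_N$ with weights proportional to $1/L(s,\pi,\mathrm{Ad})|_{s=1}$.

For $z=(z_1,\dots,z_k)$ define
\begin{equation}\label{eq:D}
\cD(z)=\prod_P\int_{\mathrm{SU}(2)}\prod_{i=1}^k\det\bigl(1-(z_i/\sqrt q)^{\deg P}g\bigr)^{-1}\mathrm dg=\frac{\mathfrak a(z)}{\prod_{i<j}(1-z_iz_j)},
\end{equation}
where $P$ runs over the monic primes. For large $q$ and $|z_i|\le q^{1/8}$ the Euler factors of $\mathfrak a$ are $1+O_k(q^{-\frac32\deg P})$, so $\mathfrak a$ is holomorphic and $O_k(1)$ there. For $I\subset\{1,\dots,k\}$ put $z_I=\prod_{i\in I}z_i$, and let $z^I$ be the vector $z$ with the entries in $I$ inverted.

\begin{thm}\label{thm:main}
For every $k\ge1$ there are $q_0$, $N_0$ and $\delta>0$ with the following property. If $p>2k+2$, $q\ge q_0$, $N\ge N_0$ is odd and $|z_1|=\dots=|z_k|=1$, then
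\begin{equation}\label{eq:main}
\Bigl|\,\mathbb E\prod_{i=1}^kL(z_i,\pi)-\sum_{|I|\text{ even}}z_I^N\,\cD(z^I)\Bigr|\le q^{-\delta N}.
\end{equation}
\end{thm}

The poles of the individual terms cancel, and the sum over $I$ is the prediction of \cite{CFKRS}. Inverting $z_1$ gives the average of $\varepsilon_\pi\prod L(z_i,\pi)$, so the theorem also treats each root number separately.

Our starting point is an idea of Entin and Pirani \cite{EP}. They evaluate a character sum as $q\to\infty$, using its square terms and the functional equation, and read off an identity on $\mathrm{USp}(2n)$ in which no arithmetic remains. We use this device to determine an algebraic object that we do not compute directly. The moment is controlled by a perverse sheaf on the space of monic polynomials $\omega$ of degree $N$. Its behavior where two roots of $\omega$ collide defines a system of quadrics. The limit $q\to\infty$, the square terms and the functional equation show that these quadrics have the Hilbert function of the spinor variety in large degrees (\S\ref{sec:limit}). This gives cancellation in a range of cohomological degrees proportional to $N$, which is what is needed for fixed $q$. Collisions of three or more roots may be wildly ramified, and we never need to understand them.

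Several other ingredients have precedents. Bounding the cohomology of such sums through a singular locus is the method of Hast and Matei \cite{HM} and Sawin \cite{Saw21}. Clearing poles with a Weyl denominator and treating each irreducible character separately comes from \cite{Saw20}. Our test vector is close to those of Nelson \cite{Nel}. Letting generators and quadratic relations control a linear range of degrees is familiar from homological stability, as in \cite{MPPRW}.

\begin{rem}
The conjecture predicts a square-root saving for every $q$, and we do not prove this: our $\delta$ is small and $q_0$ is large. We also do not treat even $N$, where Eisenstein series contribute, or remove the harmonic weights.
\end{rem}

\subsection{Application to central values}

\begin{thm}\label{thm:central}
Under the assumptions of Theorem \ref{thm:main}, the $k$-th moment of the central value $L(1,\pi)$ is $P_k(N)+O(q^{-\delta N})$. Here $P_k$ is a polynomial of degree $k(k-1)/2$, depending on $q$, with leading coefficient
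$$\mathfrak a(1,\dots,1)\prod_{0\le i<j<k}\frac1{i+j}.$$
\end{thm}

We deduce this in \S\ref{sec:central}.

\section{Cuspidal $L$-functions and the Petersson formula}

\begin{conv}
Throughout \S\S2--7, $r\ge2$ is fixed and $p>2r$. We will take $r=k+1$. Implied constants, and the constant $C$, which may change between occurrences, depend only on $r$. We write $\Res$ for the coefficient of $T^{-1}$ in the expansion at infinity, and fix a nontrivial additive character $\psi$ of $\F_q$.
\end{conv}

Let $\mathfrak o\supset\p$ be the ring of integers of $K_\infty$ and its maximal ideal. Put
$$J=\Bigl\{\mat abcd:\ a,d\in1+\p,\ c\in\p,\ b\in\p^{N+1}\Bigr\},\qquad\chi_t\mat abcd=\psi\bigl(\Res(c+tT^Nb)\bigr).$$
For $t\in\F_q$ this is a character of the group $J$. Kirillov models are taken with respect to the lower unipotent group and $\psi\circ\Res$.

\begin{lem}\label{lem:local}
An irreducible smooth representation of $\mathrm{PGL}_2(K_\infty)$ has conductor exponent $N+4$ if and only if it has a $(J,\chi_t)$-eigenvector for some $t\ne0$. In that case it is supercuspidal, $t$ is unique, and the eigenvector is a multiple of the Kirillov function $1_{1+\p}$.
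\end{lem}

\begin{proof}
Consider the Iwahori order with $b\in\p^{(N+1)/2}$ and $c\in\p^{(1-N)/2}$. Its $(N+2)$-nd congruence subgroup lies in $J$, and for $t\neq0$ the restriction of $\chi_t$ to it is a ramified simple stratum. A representation containing this stratum is supercuspidal of normalized level $(N+2)/2$, hence of conductor exponent $N+4$ \cite[\S\S12--14, 25]{BH}.

Conversely, a representation with trivial central character and odd conductor exponent $N+4$ is supercuspidal of positive level, so its tame twists have the same conductor. Define $J'\subset J$ by $c\in\p^2$ and $b\in\p^{N+2}$, so that $J/J'\cong\F_q^2$. For a tame character $\eta$, the function $\eta1_{\mathfrak o^\times}$ is the newvector of a tame twist, and so is fixed by $J'$. Summing over $\eta$ shows that $1_{1+\p}$ is fixed by $J'$.

A Kirillov function on which the lower unipotent elements of $J$ act by $\psi(\Res c)$ is supported on $1+\p$. If the diagonal elements of $J$ fix it, it is constant there. Hence $J$ acts on $1_{1+\p}$ by some $\chi_t$, and there are no other eigenvectors. If $t$ were zero, some tame twist would have conductor exponent at most $N+3$.
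\end{proof}

Thus $\mathcal F_N$ splits into families $\mathcal F_{N,t}$ with $t\in\F_q^\times$. Let $\mathbb E_t$ be the harmonic average over $\mathcal F_{N,t}$.

Let $Q_m\cong\A^{4m}$ be the space of polynomial matrices $\gamma=\mat abcd$ with $a,d$ monic of degree $m$ and $\deg b,\deg c<m$. A \emph{chain} for $\gamma$ is a sequence of modules
$$\F_q[T]^2=L_0\supset L_1\supset\dots\supset L_r=\gamma L_0.$$
Its type is $e=(e_1,\dots,e_r)$, where $e_i=\dim L_{i-1}/L_i$. Let $\cE(\gamma;z)$ be the sum of $z^e$ over all chains.

\begin{prop}\label{prop:pet}
The families $\mathcal F_{N,t}$ have equal total weight. We have $\mathbb E_t\lambda_\pi(F)=0$ for $0<\deg F\le2N$, and
$$\mathbb E_t\prod_{i=1}^rL(z_i,\pi)=\sum_{m\ge0}q^{-2m}\sum_{\substack{\gamma\in Q_m(\F_q)\\\deg b<m-N}}\cE(\gamma;z)\,\psi\Bigl(\Res\frac{c+tT^Nb}a\Bigr).$$
\end{prop}

\begin{proof}
Consider the automorphic forms that are unramified at the finite places and transform by $\chi_t$ under $J$. By Lemma \ref{lem:local} they are cuspidal, and they have an orthogonal basis with one form $f_\pi$ for each $\pi\in\mathcal F_{N,t}$. Normalize the Whittaker function of $f_\pi$ to be $1$ at the identity. Only $\alpha\in\F_q[T]\cap(1+\p)=\{1\}$ contributes to the Fourier expansion at the identity, so $f_\pi(1)=1$. By Rankin--Selberg unfolding, $\|f_\pi\|^2$ is the adjoint $L$-value times a constant independent of $\pi$ and $t$.

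The Hecke operator that sums over the sublattices of index $F$ has eigenvalue $q^{\deg F/2}\lambda_\pi(F)$. We evaluate its kernel on our space at $(1,1)$. Up to $\F_q^\times$, the polynomial matrices in $K_\infty^\times J$ are the $\gamma\in Q_m$ with $\deg b<m-N$. Hence
$$\sum_{\pi\in\mathcal F_{N,t}}\frac{\lambda_\pi(F)}{\|f_\pi\|^2}=\kappa\,q^{-\deg F/2}\sum_{\substack{\det\gamma=F\\\deg b<m-N}}\chi_t(\gamma/a),$$
with $\kappa$ independent of $t$ and $F$. Taking $F=1$ gives the first claim. If $0<m\le N$ then $b=0$ and the sum over $c$ vanishes, which gives the second. A product of Hecke operators sums over chains, which gives the third.
\end{proof}

Let $\cM_t(z)$ be the mean of $\mathbb E_{t/\tau^2}\prod_iL(z_i,\pi)$ over $\tau\in\F_q^\times$. The moment in Theorem \ref{thm:main} is the mean of $\cM_t$ over $t$. We conjugate $\gamma$ by a diagonal matrix, and detect $\deg b<m-N$ by summing over the monic polynomials $\omega$ of degree $N$, which form $\A^N$. This gives
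\begin{equation}\label{eq:sum}
\cM_t(z)=\sum_m\frac{q^{-2m-N}}{q-1}\sum_{\tau\in\F_q^\times}\ \sum_{(\gamma,\omega)\in(Q_m\times\A^N)(\F_q)}\cE(\gamma;z)\,\psi\Bigl(\frac1\tau\Res\frac{c+t\omega b}a\Bigr).
\end{equation}
The functional equation gives the first of the following facts. Proposition \ref{prop:pet} and the Hecke relations give the second.
\begin{align}
\cM_t(z)&=z_I^N\cM_t(z^I)\quad\text{for }|I|\text{ even},\label{eq:fe}\\
\cM_t(z)&\text{ and }\cD(z)\text{ have the same terms of total degree}\le2N.\label{eq:diag}
\end{align}
Expand $\cM_t=\sum_\lambda S_t(\lambda)s_\lambda$ in Schur polynomials, and put $\gap(\lambda)=\lambda_1-\lambda_2$. Theorem \ref{thm:main} will follow from these two facts and the next estimate.

\begin{prop}\label{prop:main}
$|S_t(\lambda)|\le C^Nq^{1-\gap(\lambda)/C}$.
\end{prop}

In \S\ref{sec:van} we reduce this to a statement about vanishing cycles. We describe these near simple and double roots of $\omega$ in \S\ref{sec:roots}, identify the resulting quadrics in \S\ref{sec:limit}, and bound the cohomology of the cube-free locus in \S\ref{sec:cf}. The proof is completed in \S\ref{sec:final}.

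\section{Exponential sums over polynomial matrices}\label{sec:van}

Geometry is over $\F=\overline\F_q$, with coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$. Over $\F$, rescaling $b$, $c$ and $\tau$ reduces \eqref{eq:sum} to $t=1$. So we put
$$Y_m=Q_m\times\A^N,\qquad\Phi=\Res\frac{c+\omega b}a.$$

Let $E=\overline{\mathbb Q}_\ell^{\,r}$, and let $W_\lambda$ be the representation of $\mathrm{GL}(E)$ with character $s_\lambda$. The chains of type $e$ form a smooth variety $\widetilde Q_e$, proper over $Q_m$. Let $\cE_m$ be the sum over $e$ of the pushforwards of the constant sheaves. The map $\gamma\mapsto\operatorname{coker}\gamma$ from $Q_m$ to the stack of torsion modules is smooth. So by Laumon \cite[\S3]{La2}, $\cE_m[4m]$ is the intermediate extension of the local system with stalk $\bigotimes_{\det\gamma(x)=0}E$ on the locus where $\det\gamma$ is squarefree. In particular
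$$\cE_m=\bigoplus_{|\lambda|=2m}\cE_\lambda\otimes W_\lambda$$
with each $\cE_\lambda[4m]$ self-dual, and $\cE_\lambda$ is a summand of the term of type $e=\lambda$.

For a $\mathrm{GL}(E)$-equivariant complex $\mathcal G=\bigoplus\mathcal G_\lambda\otimes W_\lambda$ on a smooth variety of dimension $M$, put $\mathcal G^\vee=\bigoplus\mathbb D(\mathcal G_\lambda)[-2M]\otimes W_\lambda$. Then $H_c^{2M-j}(\mathcal G^\vee)$ and $H^j(\mathcal G)$ are isomorphic representations.

For a function $f$ on a variety, let $\phi_f(\mathcal G)$ be the nearby cycles at $\tau=0$ of $\mathcal G\otimes\mathcal L_\psi(f/\tau)$. The inertia group $\mathcal I$ at $\tau=0$ acts on it. We use the following standard facts.
\begin{itemize}
\item[(V1)] The functor $\phi_f$ preserves perversity and commutes with duality, smooth pullback and proper pushforward. Moreover $\phi_{f+g}(\mathcal G\boxtimes\mathcal G')=\phi_f(\mathcal G)\boxtimes\phi_g(\mathcal G')$. See \cite[\S4]{Ill}; for duality we identify $\phi_{-f}$ with $\phi_f$ by $\tau\mapsto-\tau$.
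\item[(V2)] On a smooth variety, $\phi_f(\overline{\mathbb Q}_\ell)$ is supported on the critical locus \cite[1.3.1.2]{La1}. Along a family of nondegenerate critical points in $2n$ variables, with critical value $0$ and split Hessians, it is constant of rank one in degree $2n$. It is pure of weight $2n$, and $\mathcal I$ acts trivially.
\item[(V3)] If $\mathcal G[M]$ is perverse and $X$ is locally closed, then $H^i_c(X,\mathcal G)=0$ for $i>M+\dim X$.
\item[(V4)] If $W_\lambda$ occurs in $H^i_c(X,\mathcal G)$, it occurs in $H^i_c$ of some stratum of any given stratification. Given $X\to X'$, it also occurs in $H_c^{i'}$ of some fiber, with $i'\ge i-2\dim X'$.
\end{itemize}

\begin{lem}\label{lem:crit}
Let $N$ be odd or equal to $2$, and let $(\gamma,\omega)$ lie in the support of $\phi_\Phi(\cE_m)$. Then $\deg b<m-N$, $\gamma=a+b\mat01\omega0$ and $\det\gamma\mid\omega^r$. For each $\omega$ there are finitely many such $\gamma$. We have $b=0$ if $N=2$, and also if $N$ is odd and $\omega$ has more than $N-\frac N{2r}$ distinct roots.
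\end{lem}

\begin{proof}
By (V1) and (V2), some chain for $\gamma$ is a critical point of $\Phi$ on $\widetilde Q_e\times\A^N$. Varying $\omega$ gives $\deg b<m-N$. Let $\tilde\omega$ be the polynomial part of $\omega T^m/a$, and let $\xi=\mat01{\tilde\omega}0$. In the coordinates $(\gamma,\tilde\omega)$ we have $\Phi=\Res\tr(\xi\gamma T^{-m})$.

The covectors on $Q_m$ that annihilate the tangent space of $\widetilde Q_e$ at our chain are
\begin{equation}\label{eq:conormal}
\dot\gamma\longmapsto\Res\tr(\gamma^{-1}\theta\dot\gamma),\qquad\text{where $\theta$ is a polynomial matrix with }\theta L_{i-1}\subset L_i\text{ for all }i.
\end{equation}
This is the usual description of the conormals of the Grothendieck--Springer map, combined with the residue pairing between $\operatorname{End}$ and $\operatorname{Ext}^1$ of $\operatorname{coker}\gamma$. We may add right multiples of $\gamma$ to $\theta$. So we can arrange that $\gamma^{-1}\theta=\xi T^{-m}+O(T^{-m-1})$.

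Then $\theta$ is the polynomial part of $\gamma\xi T^{-m}$, which has the form $\mat01*0$. The polynomial matrix $\gamma^{-1}\theta\gamma$ is the polynomial part of $\xi\gamma T^{-m}$, which is $\mat01\omega0$. The two have the same determinant, so they are equal. Hence $\gamma$ commutes with $\theta=\mat01\omega0$, and $\gamma=a+b\theta$. Since $\theta^rL_0\subset\gamma L_0$, we get $\det\gamma\mid\omega^r$.

On the normalization of $y^2=\omega$, the function $a+by$ has finitely many possible divisors. As $a$ is monic, this gives finiteness. The function $f=(a+by)/(a-by)$ is $1+O(T^{-N/2-1})$ at infinity. Its zeros and poles lie over the roots of $\omega$ of even multiplicity. Over a root of multiplicity $\mu$ it has at most $r\mu$ poles.

If $N=2$, then either $\omega$ is squarefree, or $f$ is a rational function of $T$ whose divisor is supported at one point. In both cases $f=1$, so $b=0$. If $N$ is odd and $b\neq0$, then $f-1$ vanishes to order at least $N+2$ at infinity. The multiple roots of $\omega$ therefore have total multiplicity at least $(N+2)/r$, and $\omega$ has at most $N-\frac N{2r}$ distinct roots.
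\end{proof}

For odd $N$ put
$$\mathbf H^j=\bigoplus_mH_c^{4m+2N-j}\bigl(Y_m,\phi_\Phi(\cE_m)\bigr).$$
By Lemma \ref{lem:crit} and (V3), only $2m\le rN$ and $j\ge0$ occur.

\begin{lem}\label{lem:braden}
For odd $N$ we have
\begin{equation}\label{eq:braden}
R\Gamma_c\bigl(Y_m\times\Gm,\cE_m\otimes\mathcal L_\psi(\Phi/\tau)\bigr)\cong R\Gamma\bigl(\mathcal I,R\Gamma_c(Y_m,\phi_\Phi(\cE_m))\bigr)[-1].
\end{equation}
If $W_\lambda$ does not occur in $\mathbf H^j$ for any $j<j_0$, then $|S_t(\lambda)|\le C^Nq^{-j_0/2}$.
\end{lem}

\begin{proof}
Let $s\in\Gm$ act by multiplying the variable $T$ by $s^2$, and by the conjugation that multiplies $c$ by $s^N$ and $b$ by $s^{-N}$. Then $\Phi$ has weight $N+2$, and we give $\tau$ the same weight. The coefficient of $T^{m-i}$ in $b$ has weight $2i-N\ne0$, and all other coordinates have positive weight. Write $Y_m=Y^+\times Y^-$ according to the sign of the weight.

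Let $\mathcal G$ be the extension by zero of $\cE_m\otimes\mathcal L_\psi(\Phi/\tau)$ to $Y_m\times\A^1$, and let $i$ be the inclusion of $\tau=0$. Integrating over $\omega$ shows that the left side of \eqref{eq:braden} is $R\Gamma_c(Y^+\times\A^1,\mathcal G)$.

Braden's theorem \cite{Bra,Ric} concerns an equivariant complex on a linear representation of $\Gm$ without zero weights. It says that compactly supported cohomology on the attracting subspace equals cohomology with supports in the repelling subspace. Applying it on $Y_m\times\A^1$ and then on $Y_m$ gives
$$R\Gamma_c(Y^+\times\A^1,\mathcal G)=R\Gamma_{Y^-}(Y_m,i^!\mathcal G)=R\Gamma_c(Y^+,i^!\mathcal G).$$
Now $i^!\mathcal G=R\Gamma(\mathcal I,\phi_\Phi(\cE_m))[-1]$, and this is supported in $Y^+$ by Lemma \ref{lem:crit}. This proves \eqref{eq:braden}.

Under the hypothesis, the $\lambda$-part of the left side vanishes in degrees greater than $4m+2N+2-j_0$. By \eqref{eq:sum} and Deligne's bound on weights \cite{Del}, $|S_t(\lambda)|$ is at most $2q^{-j_0/2}$ times its total dimension.

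To bound this dimension, integrate out $\omega$ and pass to $\widetilde Q_\lambda$. Write $L_i=\gamma_1\cdots\gamma_iL_0$ with each $\gamma_i$ in Hermite normal form. Fixing the degrees of the diagonal entries gives $N^{O(1)}$ strata. Each is defined by the equation $\gamma=\gamma_1\cdots\gamma_ru$, where $u$ is a polynomial matrix of degree $O(N)$. These are $O(N)$ equations of degree at most $r+1$ in $O(N)$ variables, and the phase has degree $2$ in these variables and $1/\tau$. For $n'$ equations and a phase of degree at most $d$ in $n$ variables, Katz \cite[Theorem 12]{Kat} bounds the total dimension by $3(d+2)^{n+n'}$. This is at most $C^N$.
\end{proof}

\section{The contribution of simple and double roots}\label{sec:roots}

Let $B_m$ be the space of pairs $(\gamma,w)$ with $\gamma\in Q_m$ and $w\in\F[T]/a$. Put $\Phi=\Res((c+wb)/a)$ and $\mathcal V_m=\phi_\Phi(\cE_m)[4m]$ on $B_m$.

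This space has a description without coordinates. Let $\alpha$ and $D$ be the divisors of $a$ and $\det\gamma$, and let $\Omega$ be the sheaf of differentials on the line. Giving a point of $B_m$ amounts to giving $\alpha$, $D$ and three sections on the finite scheme $\alpha$,
$$c\,\frac{\mathrm dT}a\in\Omega(\alpha),\qquad b\,\frac a{\det\gamma\cdot\mathrm dT}\in\Omega^{-1}(D-\alpha),\qquad w\,\frac{\det\gamma\cdot\mathrm dT^2}{a^2}\in\Omega^2(2\alpha-D),$$
such that the product of the first two is $-1\in\mathcal O(D)|_\alpha$. The function $\Phi$ is the total residue of the first section plus the product of the other two.

Consequently we can take unions of data with disjoint supports, and push data forward by local changes of coordinate. The resulting maps are \'etale and respect $\Phi$. They also respect $\cE$, since it is an intermediate extension. By (V1), $\mathcal V_{m+m'}$ pulls back to $\mathcal V_m\boxtimes\mathcal V_{m'}$ on disjoint data. This is associative and commutative, with no signs because the shifts are even.

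Call a point \emph{scalar} if $\gamma=h\cdot1$ for a polynomial $h$. At such a point $w\,\mathrm dT^2$ is a quadratic differential modulo $h$. The derivative of $\Phi$ in $\gamma$ there has the form \eqref{eq:conormal} with $\theta=\mat01w0$. So a critical chain satisfies $\theta L_{i-1}\subset L_i$, and in particular $h^2\mid w^r$ for every representative $w$.

Let $U\subset\A^1$ be open, and let $\beta$ be a polynomial with no zeros in $U$. Write $U_M$ for the space of monic polynomials of degree $M$ with roots in $U$, and $U_M^\cf$ for its cube-free part. The variety
$$X_m=\{(h,\omega):\ h\text{ monic of degree }m,\ \omega\in U_M,\ h^2\mid\omega^r\}$$
is finite over $U_M$. Pull $\mathcal V_m$ back to $X_m$ by $(h,\omega)\mapsto(h\cdot1,\beta\omega)$, push it forward to $U_M$, and sum over $m$. Call the result $\cN^\beta$; the polynomial $\beta$ may also vary in a family. On the space of coprime pairs $(\omega_1,\omega_2)$ we have
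\begin{equation}\label{eq:fact}
\cN^\beta(\omega_1\omega_2)=\cN^{\beta\omega_2}(\omega_1)\otimes\cN^{\beta\omega_1}(\omega_2).
\end{equation}
The first factor is pulled back from the pair $(\omega_1,\ \beta\omega_2\bmod\omega_1^r)$. Its cohomological degrees, and its degrees as a polynomial representation of $\mathrm{GL}(E)$, are at most $r\deg\omega_1$.

\begin{lem}\label{lem:trans}
Let $f:Q_m\times U_M\to B_m$ send $(\gamma,\omega)$ to $(\gamma,\beta\omega)$. Let $(h,\omega)\in X_m$, and let $h_3$ be the part of $h$ supported at the roots of $\omega$ of multiplicity at least $3$. If $\deg h_3\le M/2$, then the base change map $f^*\phi_\Phi(\cE_m)\to\phi_{\Phi\circ f}(\cE_m)$ is an isomorphism near $(h\cdot1,\omega)$.
\end{lem}

\begin{proof}
\'Etale locally, the data split into clusters near the roots of $h$. At each root $x$ of $h$ whose multiplicity in $\omega$ is $\mu\le2$, apply a change of coordinate $T+v_x(T)$ with $\deg v_x\le r$. Let $V$ be the affine space of all tuples $(v_x)$. Near $v=0$ we obtain a map $\tilde f:V\times Q_m\times U_M\to B_m$ that extends $f$, and $\Phi\circ\tilde f$ is independent of $v$.

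It suffices to show that $\tilde f$ is smooth at our point. For then $\tilde f^*\cE_m$ is the pullback of $\cE_m$ from $Q_m$, both being intermediate extensions. The claim follows from smooth base change for $\tilde f$ and for the projection to $Q_m\times U_M$.

All variations of $\gamma$ are available, so we must span the variations of $w$ in $\F[T]/h$. A vector field $v$ changes $w=\beta\omega$ by $vw'+2v'w$, up to sign. For $v=(T-x)^j$ this has leading term a nonzero multiple of $(\mu+2j)(T-x)^{\mu+j-1}$. Only $\mu+j\le r\mu/2$ matters, and then $\mu+2j<p$. So we obtain the whole local factor of $\F[T]/h$ at a simple root, and its maximal ideal at a double root. It remains to span $\F[T]/h_3\rho$, where $\rho$ is the product of $T-x$ over the double roots. The variations of $\omega$ do this, since $\deg h_3\rho\le M$.
\end{proof}

Put $A=\bigoplus_i\Lambda^{2i}E$.

\begin{lem}\label{lem:simple}
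On the space of pairs $(x,\ \beta\bmod(T-x)^r)$ with $\beta(x)\neq0$, the complex $\cN^\beta(T-x)$ is the constant sheaf $A$ in degree $0$. The summand $\Lambda^{2i}E$ comes from a stalk of $\phi_\Phi(\cE_i)$ that is pure of weight $4i$ and has trivial $\mathcal I$-action. Near the corresponding point of $B_i$, the complex $\mathcal V_i$ is supported on scalar points.
\end{lem}

\begin{proof}
Translate the root to $0$, so that $h=T^i$ and $w=w_1T+w_2T^2+\cdots$ with $w_1\neq0$. The matrix $\theta=\mat01w0$ is a regular nilpotent endomorphism of $(\F[T]/T^i)^2$. So a critical chain exists only if all $e_j\le1$, and it is then unique. The stalk is therefore a multiple of $\Lambda^{2i}E$, and its multiplicity is computed on complete chains.

Near the critical chain, complete chains are given by
$$L_j=\gamma_1\cdots\gamma_jL_0,\qquad\gamma_j=\mat01{T-x_j}{v_j}\qquad(1\le j\le2i).$$
We have $\gamma=\gamma_1\cdots\gamma_{2i}\mat10{-\sigma}1$, where $\sigma=\sum_{j\text{ odd}}v_j$. Put $a_n=T-x_{2n}$ and $d_n=T-x_{2n-1}$. To first order in $v$ we find $a=\prod a_n$, $d=\prod d_n$ and
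$$b=\sum_nv_{2n}\prod_{l<n}a_l\prod_{l>n}d_l,\qquad c=\sum_nv_{2n-1}\Bigl(\prod_{l<n}d_l\prod_{l\ge n}a_l-d\Bigr).$$
The function $\Phi$ is odd in $v$. Its terms of degree at most two are therefore
$$\sum_{j\text{ odd}}v_j(x_j-x_{j+1}+\cdots)+w_1\sum_{j\text{ even}}v_j(x_j-x_{j+1}+\cdots).$$
This form is nondegenerate and split for all values of the parameters. All the claims follow from (V1) and (V2).
\end{proof}

Fix a trivialization in Lemma \ref{lem:simple} once and for all. Let $\mathcal S$ be the sheaf on $U_M$ obtained by pushing forward the constant sheaf $A^{\otimes M}$ from $U^M$ and taking $S_M$-invariants. Its stalk at $\prod(T-x)^{\mu_x}$ is $\bigotimes_x\Sym^{\mu_x}A$. By \eqref{eq:fact}, $\cN^\beta=\mathcal S$ on the squarefree locus.

\begin{prop}\label{prop:double}
There is a subrepresentation $A'\subset\Sym^2A$, independent of $M$, $U$ and $\beta$, such that the following hold on $U_M^\cf$.
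\begin{enumerate}
\item[(i)] $\cN^\beta[M]$ is perverse, and $(\cN^\beta)^\vee\cong\cN^\beta$.
\item[(ii)] $\mathcal H^0(\cN^\beta)$ is the subsheaf $\mathcal A\subset\mathcal S$ whose stalks have the factor $A$ at each simple root and $A'$ at each double root.
\item[(iii)] Let $\nu$ be the finite map $(\rho,\omega')\mapsto\rho^2\omega'$, where $\rho$ is squarefree of degree $n$ and $\omega'$ is cube-free and coprime to $\rho$. Then $\mathcal H^n(\cN^\beta)=\nu_*(\mathcal J\otimes\mathcal A(\omega'))$. Here $\mathcal J$ is a local system pulled back from $(\rho,\ \omega'\bmod\rho^r)$, whose stalks are polynomial representations of degree at most $2rn$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $w$ has a zero of order exactly two at $x$, and that $i\le r$. A change of coordinate $u$ carries the scalar point $((T-x)^i,w)$ to $(T^i,T^2)$. Indeed, we must solve $(u^2/2)'=\sqrt w$ to order less than $p$. So $\mathcal V_i$ is lisse along the set of these points. By Lemma \ref{lem:crit} with $N=2$ and the smoothness of $\tilde f$ in Lemma \ref{lem:trans}, it is supported on scalar points near each of them.

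Combine this with Lemmas \ref{lem:trans} and \ref{lem:simple} and with factorization. Over $U_M^\cf$, the support of $\phi_{\Phi\circ f}(\cE_m)$ near $X_m$ is contained in $X_m$, and $\cN^\beta$ is the sum of the pushforwards of these parts, shifted by $4m$. Now (V1) gives (i).

By perversity, the factor of $\cN^\beta$ at a double root lies in degrees $0$ and $1$. Also $\mathcal H^0$ has no sections supported on a proper closed subset. So it embeds in the direct image of its restriction to the squarefree locus, which is $\mathcal S$. For $M=2$ this gives a subspace of $\Sym^2A$ for each pair $(x,\ \beta\bmod(T-x)^{2r})$ with $\beta(x)\neq0$. These subspaces form a local subsystem of a constant sheaf on a connected variety, so they are all equal to one subspace $A'$. Then \eqref{eq:fact} gives (ii).

For (iii), take $\mathcal J=\mathcal H^n(\cN^{\beta\omega'}(\rho^2))$. By \eqref{eq:fact}, $\mathcal J\otimes\mathcal A$ is a direct summand of $\nu^*\mathcal H^n(\cN^\beta)$. The adjoint map $\mathcal H^n(\cN^\beta)\to\nu_*(\mathcal J\otimes\mathcal A)$ is an isomorphism on stalks by the K\"unneth formula.
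\end{proof}

For odd $N$, let $G\subset\A^N$ be the open set of polynomials with more than $N-\frac N{2r}$ distinct roots. Let $\cN$ be the sum over $m$ of the compactly supported pushforwards of $\phi_\Phi(\cE_m)[4m]$ to $\A^N$. Then $\mathbf H^j=H_c^{2N-j}(\A^N,\cN)$. The bound (V3) holds for $\cN$ with $M=N$, because the supports are quasi-finite over $\A^N$. On $G$ we have $\deg h_3\le N/2$, so Lemmas \ref{lem:crit} and \ref{lem:trans} give
\begin{equation}\label{eq:G}
\cN|_G=\cN^1|_G.
\end{equation}

\section{The limit $q\to\infty$ and the quadratic relations}\label{sec:limit}

Put $A''=\Sym^2A/A'$, and let $R_M=\Sym^MA\cap(A'\otimes A^{\otimes(M-2)})$. Then $R^*=\bigoplus R_M^*$ is the quotient of the polynomial ring $\Sym A^*$ by the space of quadrics $A''^*$. This space might depend on $p$. However, the degrees of the syzygies of any system of quadrics, and of the generators of its Koszul homology, are bounded in terms of the number of variables. So the constants below still depend only on $r$.

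\begin{prop}\label{prop:spinor}
For $M\ge C$ the character of $R_M$ is
\begin{equation}\label{eq:spinor}
\sum_{|I|\text{ even}}z_I^M\prod_{i<j}(1-z^I_iz^I_j)^{-1},
\end{equation}
and every $W_\lambda$ occurring in $R_M$ has $\gap(\lambda)=0$.
\end{prop}

\begin{proof}
Write $\chi_M$ for the character of $R_M$, and let $N\ge4r$ be odd. By (V3), removing closed sets of codimension at least two does not change $H_c^{2N}$. So \eqref{eq:G} and Proposition \ref{prop:double} give
$$\mathbf H^0\cong H^0\bigl((\A^1)^\cf_N,\mathcal A\bigr)=R_N.$$
Also $\mathbf H^0$ is a quotient of the top cohomology of the squarefree locus. By Lemma \ref{lem:simple}, $\mathcal I$ acts trivially on it, and its $m$-th summand is pure of weight $4m+2N$.

By \eqref{eq:braden}, the top cohomology of the sum \eqref{eq:sum} is therefore $R_N$, and its normalized Frobenius eigenvalues have absolute value one. All other degrees contribute $o(1)$ as $\F_q$ is extended. Choose a sequence of extensions along which the powers of these finitely many eigenvalues tend to $1$. Along it, $\cM_1\to\chi_N$ and $\mathfrak a\to1$ coefficientwise. So \eqref{eq:fe} and \eqref{eq:diag} show that
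$$\chi_N(z)=z_I^N\chi_N(z^I)\quad(|I|\text{ even}),$$
and that $\chi_N$ agrees with $\prod_{i<j}(1-z_iz_j)^{-1}$ up to degree $2N$.

The weights of $A$ are the distinct monomials $z_I$ with $|I|$ even. By the syzygy theorem,
$$\sum_M\chi_Mx^M=\frac{P(x,z)}{\prod_I(1-xz_I)}$$
for a polynomial $P$. Partial fractions give $\chi_M=\sum_Iz_I^Mc_I(z)$ for $M\ge C$, with rational functions $c_I$. The function $c_\emptyset=P(1,z)/\prod_{I\ne\emptyset}(1-z_I)$ is the coefficientwise limit of $\chi_M$, so it equals $\prod_{i<j}(1-z_iz_j)^{-1}$. The sequences $(z_I^N)$, indexed by large odd $N$, are linearly independent over $\mathbb C(z)$. The functional equation therefore forces $c_I(z)=c_\emptyset(z^I)$. This proves \eqref{eq:spinor}.

By the Weyl character formula, \eqref{eq:spinor} is the character of the space of sections of $\mathcal O(M)$ on the spinor variety of $\mathfrak{so}_{2r}$. Restriction to the big cell embeds this space in $\Sym(\Lambda^2E)$. By Littlewood's identity, every constituent $W_\lambda$ of the latter has columns of even length, so $\lambda_1=\lambda_2$.
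\end{proof}

For a polynomial representation $V$, let $\gap(V)$ be the largest gap of a constituent. By the Littlewood--Richardson rule,
\begin{equation}\label{eq:LR}
\gap(V\otimes V')\le\gap(V)+d\quad\text{if $V'$ is polynomial with degrees at most }d.
\end{equation}
Let $K_M=\bigoplus_n\Sym^{M-2n}A\otimes\Lambda^nA''$ be the dual of the degree $M$ part of the Koszul complex of our quadrics. Koszul homology is a module over $R^*$ generated in bounded degrees. So Proposition \ref{prop:spinor} and \eqref{eq:LR} give
\begin{equation}\label{eq:koszul}
\gap(H^*(K_M))\le C\quad\text{for all }M.
\end{equation}

\section{Cube-free polynomials in arithmetic progressions}\label{sec:cf}

We first extend $\mathcal A$ to a complex on all of $U_M$. For each set of $n$ disjoint pairs in $\{1,\dots,M\}$, take a constant sheaf on the corresponding diagonal of $U^M$. Its fiber has one factor $A''[-1]$ for each pair and one factor $A$ for each unpaired index. The sum of these sheaves is a complex, whose differential adds a pair by restriction and by the map $A\otimes A\to A''$. Push it forward to $U_M$, take $S_M$-invariants, and call the result $\cK$.

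The complex $\cK$ factorizes over coprime polynomials, and its stalk at $\prod(T-x)^{\mu_x}$ is $\bigotimes_xK_{\mu_x}$. In particular $\cK\simeq\mathcal A$ on $U_M^\cf$. Its term $\cK^n$ is a sum of direct summands of finite pushforwards of constant sheaves from varieties
\begin{equation}\label{eq:terms}
U^n\times\prod_IU_{M_I},\qquad\sum_IM_I=M-2n,
\end{equation}
where $I$ runs over a basis of $A$. These are smooth of dimension $M-n$. Hence $\cK[M]$ is perverse, and $\cK^\vee$ is filtered by sheaves of the same kind, the $n$-th placed in degree $n$. At a polynomial with $M_0$ distinct roots, the stalk of $\cK^\vee$ lies in degrees at most $M-M_0$.

\begin{lem}\label{lem:whole}
$\gap(H^j(U_M,\cK))\le C+2rj$ for every open $U\subset\A^1$.
\end{lem}

\begin{proof}
Filter $\cK$ by its terms. The first page of the spectral sequence is the degree $M$ part of the graded symmetric algebra on $A\otimes H^*(U)$ and $A''[-1]\otimes H^*(U)$, where $A''$ counts twice. The differential contracts two factors $A$ and multiplies their cohomology classes. Filter further by the number of factors $A''\otimes H^1(U)$. The differential on the associated graded then involves only $H^0(U)$.

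So the associated graded is a sum of complexes $K_{M-l}\otimes V$, where $V$ is built from the factors containing $H^1(U)$. In total degree $j$ there are at most $j$ such factors, so $V$ is polynomial of degree at most $2rj$. Now apply \eqref{eq:LR} and \eqref{eq:koszul}.
\end{proof}

Let $P$ be monic, $v$ a unit modulo $P$, and $S$ a finite set of points at which $P\ne0$. Let $U$ be the complement of $S$ and the roots of $P$. We call
$$\Pi=\{\omega\in U_M:\ \omega\equiv v\bmod P\}$$
a \emph{progression of degree $M$ and size} $s=\deg P+|S|$, and write $\Pi^\cf$ for its cube-free part.

Every monic $\omega$ factors uniquely as $\omega_3\omega'$, where all roots of $\omega_3$ have multiplicity at least $3$, and $\omega'$ is cube-free and coprime to $\omega_3$. On the strata used below, passing from $\omega$ to $(\omega_3,\omega')$ is a universal homeomorphism, so it does not affect cohomology.

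\begin{lem}\label{lem:prog}
There is a constant $L=L(r)$ such that $\gap\bigl(H_c^{2M-j}(\Pi^\cf,\cK^\vee)\bigr)\le L(3j+s+1)$ for all $j\ge0$.
\end{lem}

\begin{proof}
By (V3) these groups vanish for $j<0$. Every representation that occurs has $\lambda_1\le M$. So we may assume that $M>L(3j+s+1)$, where $L$ is large.

We first prove the bound with $\Pi$ in place of $\Pi^\cf$. Let $\Gamma=(\F[T]/P)^\times$, viewed as an algebraic group, and let $\mathrm{pr}:U_M\to\Gamma$ be reduction. For $M'\ge s$ we have $U_{M'}\cong\Gamma\times\Gm^{|S|}\times\A^{M'-s}$ over $\Gamma$. If $n\le j+1$, then some $M_I$ in \eqref{eq:terms} is at least $s$, so that variety is a product over $\Gamma$. The $n$-th graded piece of $R\mathrm{pr}_!\cK^\vee$ then has constant cohomology sheaves. The pieces with $n>j+1$ lie in degrees at most $2M-n\le2M-j-2$. Hence $R^i\mathrm{pr}_!\cK^\vee$ is a unipotent local system for all $i\ge2M-j$.

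Suppose that $W_\lambda$ occurs in $H_c^{2M-j}(\Pi,\cK^\vee)$. Let $i\ge2M-j$ be the largest degree in which it occurs in $R^i\mathrm{pr}_!\cK^\vee$. A nonzero unipotent local system has nonzero coinvariants. So $W_\lambda$ occurs in $H_c^{i+2\dim\Gamma}(U_M,\cK^\vee)$, hence in $H^{j_1}(U_M,\cK)$ for some $j_1\le j$. Lemma \ref{lem:whole} gives the bound.

We now treat $\Pi^\cf$ by induction on $M$. A constituent of $H_c^{2M-j}(\Pi^\cf,\cK^\vee)$ occurs in $H_c^{2M-j}(\Pi,\cK^\vee)$ or in $H_c^{2M-j-1}(\Pi\setminus\Pi^\cf,\cK^\vee)$. The first case has been dealt with. In the second, it occurs on a stratum where $\omega_3$ has degree $n\ge3$ and $n_0\le n/3$ distinct roots.

Map this stratum to the $n_0$-dimensional space of such $\omega_3$. Each fiber is the cube-free part of a progression $\Pi'$ of degree $M-n$ and size $s+n_0$. On it our complex is $\cK^\vee_{\omega_3}\otimes\cK^\vee$. The first factor lies in cohomological degrees at most $n-n_0$, and is polynomial of degree at most $rn$. By (V4), the constituent comes from $H_c^{2(M-n)-j'}(\Pi'^{\,\cf},\cK^\vee)$, where
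$$2M-j-1\le2n_0+(n-n_0)+2(M-n)-j'.$$
Thus $j'\le j+1-(n-n_0)\le j-n/3$. By induction and \eqref{eq:LR}, its gap is at most
$$rn+L(3j-n+s+n/3+1)\le L(3j+s+1).\qedhere$$
\end{proof}

\begin{prop}\label{prop:prog}
If $\beta$ has no zeros in $U$, then $\gap\bigl(H_c^{2M-j}(\Pi^\cf,\cN^\beta)\bigr)\le C(j+s+1)$.
\end{prop}

\begin{proof}
Dualize the filtration of $\cN^\beta$ by its cohomology sheaves. By Proposition \ref{prop:double}, $\cN^\beta$ is filtered on $U_M^\cf$ by the complexes $\nu_*(\mathcal J^\vee\otimes\cK^\vee)[-n]$. The source of $\nu$ has dimension $M-n$, so by (V3) only $n\le j$ can contribute.

Map $\nu^{-1}(\Pi^\cf)$ to the space of pairs $(\rho,\ \omega'\bmod\rho^r)$, which has dimension $O(j)$. The fibers are cube-free parts of progressions of degree $M-2n$ and size $s+rn$, and $\mathcal J^\vee$ is constant on them. The claim follows from (V4), Lemma \ref{lem:prog} and \eqref{eq:LR}.
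\end{proof}

\section{Final assembly}\label{sec:final}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:braden} it suffices to show that
\begin{equation}\label{eq:gap}
\gap(\mathbf H^j)\le C(j+1).
\end{equation}
Every constituent has $|\lambda|\le rN$. So we may assume that $j+1\le\eta N$ for a small constant $\eta=\eta(r)>0$.

Let $W_\lambda$ occur in $\mathbf H^j$. The complement of $G$ has dimension at most $N-\frac N{2r}$. By (V3) and \eqref{eq:G}, $W_\lambda$ occurs in $H_c^{2N-j}(G,\cN^1)$. It therefore occurs on the stratum of $G$ where $\omega_3$ has some fixed degree $n$. That stratum has dimension at most $N-2n/3$, so $n\le3j/2$ by (V3).

Map the stratum to the space of pairs $(\omega_3,\ \omega'\bmod\omega_3^r)$, which has dimension $O(j)$. A fiber is the open subset of $\Pi^\cf$ on which $\omega_3\omega'\in G$, where $\Pi$ is a progression of degree $N-n$ and size $rn$. By \eqref{eq:fact}, our complex on this fiber is $\mathcal C\otimes\cN^{\omega_3}$ with $\mathcal C$ constant. The cohomological and polynomial degrees of $\mathcal C$ are $O(j)$.

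By (V4), $W_\lambda$ occurs in the tensor product of $H^*(\mathcal C)$ with $H^i_c$ of this open subset with coefficients in $\cN^{\omega_3}$, for some $i\ge2N-O(j)$. The rest of $\Pi^\cf$ has dimension at most $N-\frac N{2r}$. If $\eta$ is small, (V3) lets us replace the open subset by $\Pi^\cf$. Proposition \ref{prop:prog} and \eqref{eq:LR} now give \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $r=k+1$. Let $\cM$ be the moment in $k$ variables, and put
$$\Delta(z)=\prod_{i<j}(z_i-z_j)(1-z_iz_j),\qquad H=\Delta\cM=\sum_eh(e)z^e,\qquad N'=N+2k-2.$$
Here $e\in[0,N']^k$. Since $\Delta(z)=z_I^{2k-2}\Delta(z^I)$, equation \eqref{eq:fe} says that $h$ is invariant under an even number of the reflections $e_i\mapsto N'-e_i$.

Define $H^+$ and $h^+$ in the same way with $k+1$ variables, so that the reflections are $e_i\mapsto N'+2-e_i$. Setting $z_{k+1}=0$ gives
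$$h(e)=h^+(e_1+1,\dots,e_k+1,0).$$
By the alternant formula for $s_\lambda$, each $h^+(e^+)$ is a sum of $O(1)$ terms $\pm S_t(\lambda)$, averaged over $t$, with $\lambda$ within $O(1)$ of the decreasing rearrangement of $e^+$. So Proposition \ref{prop:main} gives
\begin{equation}\label{eq:hplus}
|h^+(e^+)|\le C^Nq^{C-g/C},
\end{equation}
where $g$ is the difference between the two largest entries of $e^+$.

Put $\vartheta=N/4k$. Suppose that $e$ has distance at least $\vartheta$, in the supremum norm, from every vertex $N'1_I$ with $|I|$ even. Reflect the entries of $e$ that exceed $N'/2$. If this used an even number of reflections, then the largest resulting entry is at least $\vartheta$, and we reflect that entry too. In either case an odd number of reflections has made all entries at most $N'-\vartheta$. Now reflect the additional entry $0$ to $N'+2$. The total number of reflections is even, and the new vector has $g\ge\vartheta$. By \eqref{eq:hplus},
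$$|h(e)|\le C^Nq^{C-N/C}.$$

If instead all $e_i<\vartheta$, then by \eqref{eq:diag} $h(e)$ is the corresponding coefficient of
$$H_\infty=\Delta\cD=\mathfrak a(z)\prod_{i<j}(z_i-z_j).$$
The coefficients near the other even vertices follow by reflection. By Cauchy's estimate, the coefficients of $H_\infty$ of degree $d$ are $O(q^{C-d/8})$. So for large $q$ and $\frac12\le|z_i|\le2$,
\begin{equation}\label{eq:H}
H(z)-\sum_{|I|\text{ even}}z_I^{N'}H_\infty(z^I)\ll C^Nq^{C-N/C}.
\end{equation}

The left side is alternating under permutations and has the same symmetry under even inversions as $H$. It therefore vanishes on the hypersurfaces $z_i=z_j^{\pm1}$, and its quotient by $\Delta$ is holomorphic. This quotient is the difference in \eqref{eq:main}. On the tori $|z_i|=(1+i/k)^{\pm1}$ we have $|\Delta|\gg1$. By the maximum principle in each variable, the quotient is $O(C^Nq^{C-N/C})$ on the unit torus. This is at most $q^{-\delta N}$ once $q$ and $N$ are large in terms of $k$.
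\end{proof}

\section{Application to central values}\label{sec:central}

\begin{proof}[Proof of Theorem \ref{thm:central}]
Let $P_k(N)$ be the value at $z=(1,\dots,1)$ of the main term in \eqref{eq:main}. That term is the sum over $I$ in \eqref{eq:H} divided by $\Delta$. Its value is obtained by applying a fixed differential operator to this sum, so it is a polynomial in $N$.

Put $z_i=e^{x_i/N}$ with $|x_i|=i$. Each term of \eqref{eq:spinor}, taken with $k$ variables and $M=N$, is then $O(N^{k(k-1)/2})$. Also $\mathfrak a(z^I)=\mathfrak a(1,\dots,1)+O(1/N)$. Averaging over this torus shows that $P_k(N)$ is $\mathfrak a(1,\dots,1)$ times the value of \eqref{eq:spinor} at the identity, up to $O(N^{k(k-1)/2-1})$. By the Weyl dimension formula that value is
$$\prod_{0\le i<j<k}\frac{N+i+j}{i+j}.$$
Finally $\mathfrak a(1,\dots,1)>0$, since it is a convergent product of positive factors.
\end{proof}

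\begin{thebibliography}{MPPRW}
\bibitem[Bal]{Bal} O. Balkanova, \emph{The fourth moment of automorphic $L$-functions at prime power level}, thesis, 2015.
\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen, C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
\bibitem[Bra]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[BH]{BH} C. Bushnell, G. Henniart, \emph{The local Langlands conjecture for $\mathrm{GL}(2)$}, Springer, 2006.
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[EP]{EP} A. Entin, N. Pirani, \emph{Moments of traces of random symplectic matrices and hyperelliptic $L$-functions}, arXiv preprint, 2024.
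\bibitem[HM]{HM} D. Hast, V. Matei, \emph{Higher moments of arithmetic functions in short intervals: a geometric perspective}, IMRN (2019).
\bibitem[Ill]{Ill} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[Kat]{Kat} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
\bibitem[KS]{KS} J. Keating, N. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. 214 (2000).
\bibitem[KY]{KY} E. M. K{\i}ral, M. Young, \emph{The fifth moment of modular $L$-functions}, J. Eur. Math. Soc. 23 (2021).
\bibitem[KMV]{KMV} E. Kowalski, P. Michel, J. VanderKam, \emph{Mollification of the fourth moment of automorphic $L$-functions and arithmetic applications}, Invent. Math. 142 (2000).
\bibitem[La1]{La1} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
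\bibitem[La2]{La2} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem[Ma]{Ma} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.
\bibitem[MPPRW]{MPPRW} J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[Nel]{Nel} P. Nelson, \emph{Analytic isolation of newforms of given level}, Arch. Math. 108 (2017).
\bibitem[Ric]{Ric} T. Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[Saw20]{Saw20} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).
\bibitem[Saw21]{Saw21} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).
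\end{thebibliography}

\end{document}
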